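\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbD}{{\mathbb D}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbN}{{\mathbb N}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cS}{{\mathcal S}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Schwarz-Pick inequalities and interpolation]{Schwarz-Pick
inequalities and the failure of Jones's interpolation theorem on the
polydisk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  A new inequality for higher derivatives of bounded analytic
  functions is used to show that Jones's theorem on interpolation
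  between $H^q$ and $H^\infty$ fails on the polydisk in four or more
  variables. For the Schur-Agler class, an inequality of the same
  kind holds already in three variables, and it is violated by
  functions in the Schur class.
\end{abstract}

\maketitle

\section{Introduction}\label{S:introduction}

For an analytic function $\varphi(z)=\sum c_kz^k$ of modulus at most
one on the unit disk~$\bbD$, the Schwarz-Pick estimate at the origin
is the case $k=1$ of F.~Wiener's inequality
\begin{equation}\label{wiener}
  |c_k|\le 1-|c_0|^2,\qquad k\ge1 .
\end{equation}
Anderson, Dritschel, and Rovnyak \cite{ADR} used unitary realizations
to extend \eqref{wiener}, together with the corresponding estimates at
other points, to the Schur-Agler class on the polydisk and ball. They
asked whether their estimates are sharp, and whether other bounded
analytic functions can violate them. Behind both questions lies the
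problem of finding what restrictions boundedness places on the
derivatives of an analytic function of several variables. We show
that there are restrictions which have no counterpart in one or two
variables, and that they destroy the interpolation theory of Hardy
spaces at the endpoint $H^\infty$.

We write $\bbN=\{0,1,2,\dots\}$ and
$\varphi(z)=\sum_{\alpha\in\bbN^d}c_\alpha z^\alpha$, so that
$c_\alpha=\partial^\alpha\varphi(0)/\alpha!$. For functions, the
norms $\|\cdot\|_p$ and the inner product refer to normalized Lebesgue
measure $\sigma$ on the torus $\bbT^d$. The Hardy spaces of the
polydisk $\bbD^d$ are denoted $H^p$, and the {\bf Schur class} is the
closed unit ball of $H^\infty$.

\subsection{The Schur class and the Hardy spaces}
When $d=1$, a theorem of Jones \cite{jones} identifies the real and
complex interpolation spaces between $H^q$ and $H^\infty$:
\begin{equation}\label{jones}
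  (H^q,H^\infty)_{\theta,p}=[H^q,H^\infty]_\theta=H^p,
  \qquad \frac1p=\frac{1-\theta}{q}\,.
\end{equation}
Here $1\le q<\infty$ and $0<\theta<1$. A companion fact is that
analytic functions can be truncated without loss of analyticity. We
say that $\bbD^d$ has the {\bf truncation property} if there is a
constant $\kappa$ such that to every analytic polynomial $f$ there
corresponds $\varphi\in H^\infty$ with
\begin{equation}\label{truncation}
  \|\varphi\|_\infty\le\kappa,\qquad
  \|f-\varphi\|_2\le\kappa\,\|(|f|-1)_+\|_2 .
\end{equation}
In the terminology of Pisier \cite{pisier}, this says that
$(H^2,H^\infty)$ is $K$-closed in $(L^2,L^\infty)$. The disk has this
property; see \cite{jones}, and for other proofs Pisier \cite{pisier}
and Bourgain \cite{bourgain}. Kislyakov and Xu \cite{KX} proved it
for the bidisk, along with the real interpolation formula in
\eqref{jones}. Interpolation between Hardy spaces with two finite
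exponents behaves as expected in every dimension (see Xu \cite{xu}).
The endpoint $H^\infty$ for $d\ge3$ is a long-standing problem
\cite{kislyakovsurvey,KZ}, which to our knowledge has not been decided
for any such $d$.

Our main result is that both \eqref{jones} and \eqref{truncation} are
false for every $d\ge4$. A polynomial can be arbitrarily close to the
unit ball of $L^\infty$ and yet remain at distance at least $1/3$ from
an arbitrarily large ball of $H^\infty$ (Theorem~\ref{T:truncation}).
Moreover, there is a function which belongs to $H^p$ for all
$p<\infty$ but to none of the real or complex interpolation spaces
between any $H^q$ and $H^\infty$ (Theorem~\ref{T:interpolation}). The
cause is an extension of \eqref{wiener} in which one coefficient is
replaced by the Euclidean norm of many long sums of coefficients
(Theorem~\ref{T:inequality}). We do not settle the case $d=3$.

\subsection{The Schur-Agler class}
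The {\bf Schur-Agler class} consists of the analytic functions
$\varphi$ on $\bbD^d$ such that $\|\varphi(T_1,\dots,T_d)\|\le1$ for
all commuting strict contractions $T_1,\dots,T_d$ on Hilbert space.
By a theorem of Agler \cite{agler}, these are exactly the functions
which have a {\bf unitary realization}
\begin{equation}\label{realization}
  \varphi(z)=D+CZ(z)(I-AZ(z))^{-1}B,\qquad
  Z(z)=z_1E_1+\dots+z_dE_d .
\end{equation}
Here $U=\left(\begin{smallmatrix}A&B\\ C&D\end{smallmatrix}\right)$ is
unitary on $\cH\oplus\bbC$ for a Hilbert space $\cH$, and
$E_1,\dots,E_d$ are orthogonal projections on $\cH$ with sum $I$. By
the inequalities of von Neumann and And\^o, every function in the
Schur class has such a realization when $d\le2$. For $d\ge3$ the
Schur-Agler class is smaller \cite{varopoulos}, and Ray \cite{ray} has
recently shown that no constant multiple of it contains the Schur
class. See Hartz \cite{hartz} for upper bounds.

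Knese \cite{knese} raised the question whether membership in the
Schur-Agler class entails special properties of absolute convergence.
We show that it does. For example, on $\bbD^3$ there are sets
$\Lambda$ of $L^3$ multi-indices, with $L$ arbitrarily large, such
that
\begin{equation*}
  \sum_{\alpha\in\Lambda}|c_\alpha|\le 6L\,(1-|c_0|^2)
\end{equation*}
throughout the Schur-Agler class. Parseval's identity gives only the
bound $L^{3/2}$, and that order is attained in the Schur class
(Theorem~\ref{T:agler}). Thus the method of \cite{ADR} can be made to
yield derivative estimates which separate the two classes by an
arbitrarily large factor.

In \S\ref{S:general} we prove the general estimates which are used in
both parts of the paper. The Schur class is treated in
\S\ref{S:schur}, and the Schur-Agler class in \S\ref{S:agler}. Some
remaining problems are listed in \S\ref{S:remarks}.

\section{Estimates of coefficients from a realization}\label{S:general}

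In this section $\varphi$ has the form \eqref{realization}, and
\begin{equation*}
  \delta=1-|\varphi(0)|^2 .
\end{equation*}
We regard $B$ and $C^*$ as vectors in $\cH$. Since $U$ is unitary,
$\|B\|^2=\|C^*\|^2=\delta$. Define vectors $\psi_\beta$ and
$\chi_\gamma$ by
\begin{equation*}
  (I-AZ(z))^{-1}B=\sum_\beta\psi_\beta z^\beta,\qquad
  (I-A^*Z(z))^{-1}C^*=\sum_\gamma\chi_\gamma z^\gamma .
\end{equation*}
Let $e_1,\dots,e_d$ be the standard basis of $\bbZ^d$. The {\bf edge}
$(\beta,j)$ is the step from $\beta\in\bbN^d$, its tail, to
$\beta+e_j$, its head. A {\bf path} is a finite or infinite sequence
of consecutive edges which starts at the origin.

The first lemma refines the orthogonality argument which is used for
the polydisk in \cite[\S3]{ADR}. The conservation law behind it is
familiar in multidimensional systems theory \cite{BSV}.

\begin{lemma}\label{L:flow}
  Let $\cS$ be a set of edges such that no path contains more than $L$
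  of them. Then
  \begin{equation*}
    \sum_{(\beta,j)\in\cS}\|E_j\psi_\beta\|^2\le L\delta
    \qquad\text{and}\qquad
    \sum_{(\gamma,j)\in\cS}\|E_j\chi_\gamma\|^2\le L\delta .
  \end{equation*}
\end{lemma}

\begin{proof}
  We may assume that $\delta>0$. Set $y_0=B$, and for $\beta\ne0$ set
  \begin{equation*}
    y_\beta=\sum_{j:\,\beta_j\ge1}E_j\psi_{\beta-e_j} .
  \end{equation*}
  Comparison of coefficients gives $\psi_0=B$ and
  \begin{equation}\label{recursion}
    \psi_\beta=Ay_\beta,\qquad c_\beta=Cy_\beta,\qquad\beta\ne0 .
  \end{equation}
  The projections $E_j$ have orthogonal ranges, so for $\beta\ne0$,
  \begin{equation}\label{conservation}
    \sum_j\|E_j\psi_\beta\|^2=\|\psi_\beta\|^2\le\|y_\beta\|^2
    =\sum_{j:\,\beta_j\ge1}\|E_j\psi_{\beta-e_j}\|^2 .
  \end{equation}
  Construct a random path as follows. On reaching $\beta$, it takes
  the edge $(\beta,j)$ with probability
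  $\|E_j\psi_\beta\|^2/\|y_\beta\|^2$, read as zero if $y_\beta=0$,
  and it stops with the remaining probability. By
  \eqref{conservation} and induction on $\beta_1+\dots+\beta_d$, the
  path reaches $\beta$ with probability $\|y_\beta\|^2/\delta$ and
  contains $(\beta,j)$ with probability $\|E_j\psi_\beta\|^2/\delta$.
  The expected number of its edges in $\cS$ is at most $L$, which is
  the first inequality. The second is the first applied to $U^*$.
\end{proof}

\begin{lemma}\label{L:antichain}
  Let $\Lambda\subseteq\bbN^d\setminus\{0\}$, and suppose that no two
  elements of $\Lambda$ are comparable in the coordinatewise order.
  Then $\sum_{\alpha\in\Lambda}|c_\alpha|^2\le\delta^2$.
\end{lemma}

\begin{proof}
  A path contains at most one edge whose head is in $\Lambda$. By
  Lemma~\ref{L:flow} and \eqref{conservation},
  $\sum_{\alpha\in\Lambda}\|y_\alpha\|^2\le\delta$. By
  \eqref{recursion}, $|c_\alpha|^2\le\delta\|y_\alpha\|^2$.
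\end{proof}

\begin{lemma}\label{L:cut}
  Let $\alpha\ne0$. Let $\cC$ be a set of edges $(\beta,j)$ with
  $\beta+e_j\le\alpha$, such that every path which ends at $\alpha$
  contains exactly one of them. Then
  \begin{equation*}
    c_\alpha=\sum_{(\beta,j)\in\cC}
    \ip{E_j\psi_\beta}{E_j\chi_{\alpha-\beta-e_j}}_{\cH}\,.
  \end{equation*}
\end{lemma}

\begin{proof}
  Expanding \eqref{realization}, we see that $c_\alpha$ is the sum of
  the products
  \begin{equation*}
    CE_{j_n}AE_{j_{n-1}}A\cdots AE_{j_1}B
  \end{equation*}
  over all paths ending at $\alpha$, where $j_1,\dots,j_n$ are the
  directions of the successive edges. In the same way, $\psi_\beta$
  is the sum of $AE_{j_s}\cdots AE_{j_1}B$ over the paths ending at
  $\beta$, and $\chi_\gamma^*$ is the sum of
  $CE_{j_s}A\cdots E_{j_1}A$ over the paths ending at $\gamma$. Hence
  the paths to $\alpha$ which contain $(\beta,j)$ contribute
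  $\chi^*_{\alpha-\beta-e_j}E_j\psi_\beta$ to $c_\alpha$.
\end{proof}

To construct examples we use a matrix product of Rudin-Shapiro type.
Its use to produce bounded analytic functions with prescribed lacunary
coefficients is due to Fournier \cite{fournier}. What matters for us
is that neither the first nor the last factor of a term in \eqref{Phi}
is conjugated.

\begin{lemma}\label{L:product}
  For complex numbers $x_1,\dots,x_M$, set
  \begin{equation}\label{Phi}
    \Phi(x_1,\dots,x_M)=\sum_{s\ge0}\;\sum_{k_0<k_1<\dots<k_{2s}}
    (-1)^s\,x_{k_0}\bar x_{k_1}x_{k_2}\cdots\bar x_{k_{2s-1}}x_{k_{2s}} .
  \end{equation}
  Then $|\Phi(x_1,\dots,x_M)|\le\exp\big(\frac12\sum_k|x_k|^2\big)$.
\end{lemma}

\begin{proof}
  The sum \eqref{Phi} is the upper right entry of
  \begin{equation*}
    \begin{pmatrix}1&x_1\\-\bar x_1&1\end{pmatrix}\cdots
    \begin{pmatrix}1&x_M\\-\bar x_M&1\end{pmatrix},
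  \end{equation*}
  and the $k$-th factor is $(1+|x_k|^2)^{1/2}$ times a unitary matrix.
\end{proof}

\section{The Schur class on the polydisk}\label{S:schur}

Throughout this section, $d\ge4$. Given positive integers $M$, $n$,
and $Q\ge n+2$, define
\begin{equation*}
  s_0=0,\qquad s_1=1,\qquad s_{k+1}=Qs_k-s_{k-1},\quad k\ge1 .
\end{equation*}
By induction the sequence is increasing, and therefore
\begin{equation}\label{growth}
  s_{k+1}\ge(Q-1)s_k,\qquad
  s_1+\dots+s_{k-1}\le\frac{s_k}{Q-2}\,,\qquad k\ge1 .
\end{equation}
Introduce the monomials
\begin{equation*}
  X_k=z_1^{s_k}z_3^{s_{M+1-k}},\qquad
  Y_k=z_2^{s_k}z_4^{s_{M+1-k}},\qquad k=1,\dots,M .
\end{equation*}
As $k$ increases, the exponents of $z_1,z_2$ increase and those of
$z_3,z_4$ decrease. The monomials $X_k^jY_k^{n-j}$, $1\le k\le M$,
$0\le j\le n$, are distinct. Write $c_{k,j}$ for the coefficient of
$X_k^jY_k^{n-j}$ in the Taylor series of $\varphi$.

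\begin{theorem}\label{T:inequality}
  For every function $\varphi$ in the Schur class on $\bbD^d$,
  \begin{equation}\label{main}
    \bigg(\sum_{k=1}^M\Big|\sum_{j=0}^nc_{k,j}\Big|^2\bigg)^{1/2}
    \le1-|\varphi(0)|^2 .
  \end{equation}
\end{theorem}

Equality holds when $\varphi$ is one of the monomials
$X_k^jY_k^{n-j}$. The proof uses a lattice which is familiar from the
theory of Hirzebruch-Jung continued fractions \cite[\S2.6]{fulton}.

\begin{lemma}\label{L:lattice}
  Let $G$ be the subgroup of $\bbZ^2$ generated by the vectors
  $v_k=(s_k,s_{M+1-k})$, $k=0,\dots,M+1$. If $1\le k\le M$, $v\in G$,
  and $0\le v\le nv_k$ coordinatewise, then $v=jv_k$ for an integer
  $j$ with $0\le j\le n$.
\end{lemma}

\begin{proof}
  Since $v_{i-1}+v_{i+1}=Qv_i$ for $i=1,\dots,M$, any two consecutive
  vectors $v_i,v_{i+1}$ generate $G$. The vectors $v_0$ and $v_{M+1}$
  lie on the positive coordinate axes, and the slopes of
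  $v_0,\dots,v_{M+1}$ are strictly decreasing. Hence
  $v=av_i+bv_{i+1}$ for some $i$ and some $a,b\ge0$. These numbers
  are integers because $v_i,v_{i+1}$ form a basis of~$G$.

  If $l>k$, the first coordinate of $v_l$ exceeds that of $nv_k$, by
  \eqref{growth}. If $l<k$, the same is true of the second
  coordinate. So no vector other than $v_k$ can occur in $v$ with a
  positive coefficient.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:inequality}]
  Setting the other variables equal to zero, we may assume that $d=4$.
  As in Wiener's proof of \eqref{wiener}, we average over roots of
  unity. The pairs $(\omega_1,\omega_3)\in\bbT^2$ such that
  $\omega_1^a\omega_3^b=1$ for all $(a,b)\in G$ form a finite group.
  The mean of $\varphi(\omega_1z_1,z_2,\omega_3z_3,z_4)$ over this
  group is
  \begin{equation*}
    \varphi_G(z)=\sum_{(\alpha_1,\alpha_3)\in G}c_\alpha z^\alpha .
  \end{equation*}
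  Thus $F(\zeta,\eta)=\varphi_G(\zeta,\zeta,\eta,\eta)$ is in the
  Schur class on $\bbD^2$, and $F(0)=\varphi(0)$. The coefficient of
  $F$ with index $nv_k$ is the sum of all $c_\alpha$ such that
  \begin{equation*}
    (\alpha_1,\alpha_3)\in G,\qquad
    (\alpha_1,\alpha_3)+(\alpha_2,\alpha_4)=nv_k .
  \end{equation*}
  By Lemma~\ref{L:lattice}, this sum is $\sum_{j=0}^nc_{k,j}$. No two
  of the indices $nv_1,\dots,nv_M$ are comparable, and $F$ has a
  unitary realization because it is a function of two variables.
  Lemma~\ref{L:antichain}, applied to $F$, gives \eqref{main}.
\end{proof}

Each inner sum in \eqref{main} pairs $\varphi$ with a Dirichlet
kernel, which is a sharply peaked function. However, the kernels for
different $k$ are nearly independent, and so their sum is not peaked.
This produces functions of moderate size which are almost orthogonal
to the whole Schur class.

\begin{theorem}\label{T:orthogonal}
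  For every positive integer $N$ there is an analytic polynomial $g$
  such that
  \begin{equation}\label{size}
    \|g\|_2=1,\qquad\|g\|_\infty\le N,\qquad
    \int_{\bbT^d}e^{|g|/2}\,d\sigma\le11,
  \end{equation}
  and
  \begin{equation}\label{orthogonal}
    |\ip{\varphi}{g}|\le\frac{3}{\sqrt N}\,\|\varphi\|_\infty,
    \qquad\varphi\in H^\infty .
  \end{equation}
\end{theorem}

Since $x^p\le(2p/e)^pe^{x/2}$ for $x\ge0$, it follows from
\eqref{size} that
\begin{equation}\label{moments}
  \|g\|_p\le9p,\qquad1\le p<\infty,
\end{equation}
whatever the value of $N$. The independence that we need is contained
in the next lemma, where $\bbE$ denotes the mean over $\bbT^{2M}$.

\begin{lemma}\label{L:independent}
  Fix $M$, and let $F$ be a continuous function on $\bbT^{2M}$. Then
  \begin{equation*}
    \lim_{Q\to\infty}\int_{\bbT^d}F(X_1,Y_1,\dots,X_M,Y_M)\,d\sigma
    =\bbE F .
  \end{equation*}
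  If $F$ is a trigonometric polynomial, the integral equals $\bbE F$
  for all large~$Q$.
\end{lemma}

\begin{proof}
  If $i_1,\dots,i_M$ are integers, not all zero, then
  $\sum i_ks_k\ne0$ as soon as $Q-2>\max|i_k|$, by \eqref{growth}.
  Looking at the exponents of $z_1$ and $z_2$, we see that each
  nonconstant character of $\bbT^{2M}$ gives the integral zero for
  large $Q$. This proves the second assertion, and the first follows
  by uniform approximation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:orthogonal}]
  Take $n=N+1$. For the moment let $M$ and $Q\ge N+3$ be arbitrary,
  and set
  \begin{equation}\label{defg}
    g_k=\frac1{\sqrt{MN}}\sum_{j=1}^NX_k^jY_k^{N+1-j},\qquad
    g=g_1+\dots+g_M .
  \end{equation}
  Then $\|g\|_2=1$ and $\|g\|_\infty\le\sqrt{MN}$. Let $\varphi$ be
  in the Schur class. Parseval's identity gives
  $\sum_k|c_{k,0}+c_{k,n}|^2\le2$. By \eqref{main} and the triangle
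  inequality,
  \begin{equation*}
    |\ip{\varphi}{g}|
    \le\frac1{\sqrt N}
    \bigg(\sum_{k=1}^M\Big|\sum_{j=1}^Nc_{k,j}\Big|^2\bigg)^{1/2}
    \le\frac{1+\sqrt2}{\sqrt N}\,.
  \end{equation*}
  This proves \eqref{orthogonal} for all such $M$ and $Q$.

  Let $\xi_k$ be the function on $\bbT^{2M}$ obtained from $g_k$ by
  treating $X_1,Y_1,\dots,X_M,Y_M$ as independent variables. Then
  $\xi_1,\dots,\xi_M$ are independent, and
  \begin{equation}\label{model}
    \bbE\,\xi_k=0,\qquad\bbE|\xi_k|^2=\frac1M\,,\qquad
    |\xi_k|^2\le\frac NM\,.
  \end{equation}
  Now choose $M=N$, so that $\|g\|_\infty\le N$ and $|\xi_k|\le1$.
  Since $e^x\le1+x+x^2$ on $[-1,1]$, we have
  $\bbE\,e^{\re(\omega\xi_k)}\le1+1/M$ whenever $|\omega|=1$. With
  $\xi=\xi_1+\dots+\xi_M$, it follows that
  \begin{equation*}
    \bbE\,e^{|\xi|/2}\le\sum_{\omega^4=1}\bbE\,e^{\re(\omega\xi)}
    \le4e<11 .
  \end{equation*}
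  By Lemma~\ref{L:independent}, \eqref{size} holds when $Q$ is large.
\end{proof}

We can now show that $\bbD^d$ does not have the truncation property.

\begin{theorem}\label{T:truncation}
  Let $d\ge4$. For any $\lambda>0$, $\varepsilon>0$, and
  $1\le p<\infty$, there is an analytic polynomial $f$ such that
  \begin{equation}\label{nearlybounded}
    \|(|f|-1)_+\|_p<\varepsilon,
  \end{equation}
  and $\|f-\varphi\|_2\ge\frac13$ for every $\varphi\in H^\infty$ with
  $\|\varphi\|_\infty\le\lambda$.
\end{theorem}

\begin{proof}
  Fix $N$ with $3\lambda/\sqrt N\le1/6$. We shall choose $M$ and then
  $Q\ge N+3$. With $g_k$ and $g$ as in \eqref{defg}, define a
  trigonometric polynomial on $\bbT^d$ by
  \begin{equation*}
    f=\tfrac12\,\Phi(g_1,\dots,g_M).
  \end{equation*}

  We first check that $f$ is analytic. Consider a monomial which
  arises from the term of \eqref{Phi} with indices
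  $k_0<\dots<k_{2s}$. Its exponents of $z_1$ and $z_2$ each have the
  form
  \begin{equation*}
    \sum_{i=0}^{2s}(-1)^i\,j_i\,s_{k_i},\qquad1\le j_i\le N .
  \end{equation*}
  The term with the largest $s_{k_i}$ is the last one, and it has a
  plus sign. Since $N<Q-2$, the sum is positive by \eqref{growth}.
  The exponents of $z_3$ and $z_4$ have the same form with
  $s_{M+1-k_i}$ in place of $s_{k_i}$. Now the first term dominates,
  and it too has a plus sign. Thus $f$ is an analytic polynomial.

  Next let $\tilde f=\frac12\Phi(\xi_1,\dots,\xi_M)$ and
  $S=\sum_k|\xi_k|^2$. By Lemma~\ref{L:product},
  $|\tilde f|\le\frac12e^{S/2}$. By \eqref{model} and independence,
  $S\le N$, $\bbE S=1$, and $\bbE(S-1)^2\le N/M$. Since
  $|\tilde f|\le1$ wherever $S\le4/3$, Chebyshev's inequality gives
  \begin{equation*}
    \bbE(|\tilde f|-1)_+^p\le e^{pN/2}\,\frac{9N}{M}\,.
  \end{equation*}
  Fix $M$ so large that the right side is less than $\varepsilon^p$.

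  A term of \eqref{Phi} with $s\ge1$ is orthogonal to each $\xi_k$,
  because it contains an independent factor of mean zero whose index
  is not $k$. Hence
  $\bbE\big(\tilde f\,\overline{(\xi_1+\dots+\xi_M)}\big)=\frac12$.
  By Lemma~\ref{L:independent}, we can choose $Q$ so that
  \eqref{nearlybounded} holds and $\ip fg=\frac12$. If
  $\|\varphi\|_\infty\le\lambda$, then \eqref{orthogonal}, which was
  proved for all $M$ and $Q$, yields
  \begin{equation*}
    \|f-\varphi\|_2\ge|\ip{f-\varphi}{g}|
    \ge\frac12-\frac{3\lambda}{\sqrt N}\ge\frac13\,.\qedhere
  \end{equation*}
\end{proof}

To discuss interpolation spaces, set
\begin{equation*}
  K(t,f)=\inf\big\{\|f-\varphi\|_1+t\|\varphi\|_\infty\colon
  \varphi\in H^\infty\big\},\qquad f\in H^1,\ t>0 .
\end{equation*}

\begin{theorem}\label{T:interpolation}
  Let $d\ge4$. There is a function $f\in\bigcap_{p<\infty}H^p$ such
  that
  \begin{equation}\label{slow}
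    \limsup_{t\to0}\;(\log t)^2\,K(t,f)=\infty .
  \end{equation}
  This function belongs to none of the spaces
  $(H^q,H^\infty)_{\theta,r}$ or $[H^q,H^\infty]_\theta$, where
  $1\le q<\infty$, $0<\theta<1$, and $1\le r\le\infty$.
\end{theorem}

\begin{proof}
  Let $g=g^{(N)}$ be as in Theorem~\ref{T:orthogonal}, and put
  $t_N=6/\sqrt N$. We claim that
  \begin{equation}\label{Kbound}
    K(t_N,g)\ge\frac1{8\log(88N^2)}\,.
  \end{equation}
  It is enough to consider $\varphi\in H^\infty$ with
  $t_N\|\varphi\|_\infty\le1$. Then $|\ip{\varphi}{g}|\le\frac12$ by
  \eqref{orthogonal}, and $|g-\varphi|\le2N$. For any $R>0$,
  \eqref{size} gives
  \begin{align*}
    \frac12\le|\ip{g-\varphi}{g}|
    &\le R\,\|g-\varphi\|_1+2N^2\sigma\{|g|>R\}\\
    &\le R\,\|g-\varphi\|_1+22N^2e^{-R/2}.
  \end{align*}
  The choice $R=2\log(88N^2)$ makes the last term equal to $\frac14$,
  and \eqref{Kbound} follows.

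  Let $\cE$ be the Banach space of all $f\in H^1$ for which the norm
  $\sup_{1\le p<\infty}\|f\|_p/p$ is finite. The functions
  $f\mapsto(\log t_N)^2K(t_N,f)$ are continuous seminorms on $\cE$.
  By \eqref{moments} and \eqref{Kbound}, they are not uniformly
  bounded on its unit ball. The principle of uniform boundedness
  gives $f\in\cE$ which satisfies \eqref{slow}.

  Finally, since $H^q\subseteq H^1$, each of the interpolation spaces
  in the statement is contained in $(H^1,H^\infty)_{\theta,\infty}$
  \cite[Theorems 3.4.1 and 4.7.1]{BL}. The elements of that space
  satisfy $K(t,f)=O(t^\theta)$, which is incompatible with
  \eqref{slow}.
\end{proof}

In particular, there is no Riesz-Thorin theorem for these Hardy
spaces, even with a constant.

\begin{corollary}
  Let $d\ge4$. There are operators $T_N$ of rank one which are
  contractions on both $H^2$ and $H^\infty$, and whose norms on $H^p$
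  tend to infinity with $N$ for every $p$ with $2<p<\infty$.
\end{corollary}

\begin{proof}
  Let $g$ be as in Theorem~\ref{T:orthogonal}, let
  $u=N^{-1/2}(1+z_1+\dots+z_1^{N-1})$, and set
  $T_N\varphi=\frac13\ip{\varphi}{g}\,u$. Since $\|u\|_2=1$ and
  $\|u\|_\infty=\sqrt N$, this is a contraction on $H^2$ and, by
  \eqref{orthogonal}, on $H^\infty$. We have
  $|u|\ge\frac12\sqrt N$ when $|\arg z_1|\le1/N$. Therefore
  $\|T_Ng\|_p\ge\frac16N^{1/2}(\pi N)^{-1/p}$, while $\|g\|_p\le9p$.
\end{proof}

\section{The Schur-Agler class on the polydisk}\label{S:agler}

In the Schur-Agler class, three variables suffice, and absolute values
can be placed on the individual coefficients.

Let $d=2m-1$, where $m\ge2$, and let $I_1,\dots,I_r$ be the subsets of
$\{1,\dots,d\}$ with $m$ elements. Thus $r=\binom dm$. Fix an
integer $L\ge2$. For $\nu=(\nu_1,\dots,\nu_r)$ in
$\{0,\dots,L-1\}^r$ and $j=1,\dots,d$, set
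\begin{equation*}
  h_j(\nu)=\sum_{i:\,j\in I_i}\nu_i\,L^{r-i}
          +\sum_{i:\,j\notin I_i}(L-1-\nu_i)\,L^{r-i}.
\end{equation*}
Each $h_j$ is one-to-one. Let $\Lambda$ be the set of the $L^r$
multi-indices
\begin{equation*}
  \alpha(\nu)=\big(2\cdot3^{h_1(\nu)},\dots,2\cdot3^{h_d(\nu)}\big).
\end{equation*}

\begin{theorem}\label{T:agler}
  Let $d=2m-1$ and $\Lambda$ be as above.

  \noindent$(i)$ For every function $\varphi$ in the Schur-Agler class
  on $\bbD^d$,
  \begin{equation}\label{agler}
    \sum_{\alpha\in\Lambda}|c_\alpha|\le mrL\,(1-|\varphi(0)|^2).
  \end{equation}

  \noindent$(ii)$ There is a polynomial in the Schur class on $\bbD^d$
  in which $z^\alpha$ has the coefficient $(eL)^{-r/2}$ for every
  $\alpha\in\Lambda$. For this polynomial the left side of
  \eqref{agler} equals $(L/e)^{r/2}$.
\end{theorem}

The case $m=2$, $r=3$ is the example in \S\ref{S:introduction}. For
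$I\subseteq\{1,\dots,d\}$, call a subset of $\Lambda$ an
{\bf $I$-chain} if it can be ordered so that every coordinate with
index in $I$ is increasing.

\begin{lemma}\label{L:chain}
  If $I$ has $m$ elements, every $I$-chain has at most $L$ elements.
\end{lemma}

\begin{proof}
  Let $\alpha(\nu)$ precede $\alpha(\nu')$ in the chain, and let $i$
  be the first index with $\nu_i\ne\nu_i'$. The set of $j$ with
  $h_j(\nu)<h_j(\nu')$ is either $I_i$ or its complement. It contains
  $I$, and the complement of $I_i$ has only $m-1$ elements, so
  $I=I_i$. Thus $i$ is determined by $I$, and distinct members of the
  chain have distinct values of $\nu_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:agler}]
  (i) Represent $\varphi$ in the form \eqref{realization}. For
  $\alpha\in\Lambda$, a set $I$ with $m$ elements, and $j\in I$, let
  $\cC_{I,j}(\alpha)$ consist of the edges $(\beta,j)$ such that
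  \begin{equation*}
    \beta_j=\frac{\alpha_j}2-1,\qquad
    \frac{\alpha_l}2\le\beta_l\le\alpha_l\quad(l\in I\setminus\{j\}),
    \qquad\beta_l<\frac{\alpha_l}2\quad(l\notin I).
  \end{equation*}
  On a path which ends at $\alpha$, there is for each $j$ exactly one
  edge along which the $j$-th coordinate rises to $\alpha_j/2$. The
  $m$-th of these $d$ edges belongs to one of the sets
  $\cC_{I,j}(\alpha)$, and no other edge of the path does. So
  Lemma~\ref{L:cut} applies to the disjoint union of these $mr$ sets.
  Write
  \begin{equation*}
    \cC'_{I,j}(\alpha)=\{(\alpha-\beta-e_j,\,j)\colon
    (\beta,j)\in\cC_{I,j}(\alpha)\}.
  \end{equation*}
  By Lemma~\ref{L:cut} and the Cauchy-Schwarz inequality,
  \begin{equation}\label{CS}
    \sum_{\alpha\in\Lambda}|c_\alpha|\le\sum_{I,j}
    \bigg(\sum_{\alpha\in\Lambda}\sum_{\cC_{I,j}(\alpha)}
       \|E_j\psi_\beta\|^2\bigg)^{1/2}
    \bigg(\sum_{\alpha\in\Lambda}\sum_{\cC'_{I,j}(\alpha)}
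       \|E_j\chi_\gamma\|^2\bigg)^{1/2}.
  \end{equation}

  Fix $I$ and $j$. All edges in $\cC_{I,j}(\alpha)$ have direction
  $j$ and the same value of $\beta_j$, and this value determines
  $\alpha$. Hence these sets are disjoint for distinct $\alpha$, and
  a path contains at most one edge from each. The head of an edge in
  $\cC_{I,j}(\alpha)$ has its $l$-th coordinate in
  $[\alpha_l/2,\alpha_l]$ for every $l\in I$. For fixed $l$, these
  intervals are disjoint as $\alpha$ varies over $\Lambda$. Since
  coordinates never decrease along a path, the multi-indices $\alpha$
  for which a given path meets $\cC_{I,j}(\alpha)$ form an $I$-chain.
  By Lemmas \ref{L:chain} and \ref{L:flow}, the first double sum in
  \eqref{CS} is at most $L\delta$.

  An edge $(\gamma,j)$ in $\cC'_{I,j}(\alpha)$ has
  $\gamma_j=\alpha_j/2$ and $\alpha_l/2<\gamma_l\le\alpha_l$ for
  $l\notin I$. The same argument therefore applies with tails in
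  place of heads, and with $I$ replaced by
  $\{j\}\cup(\{1,\dots,d\}\setminus I)$. This set also has $m$
  elements, so the second double sum is at most $L\delta$. This
  proves \eqref{agler}.

  (ii) Set
  \begin{equation*}
    \Psi(x_1,\dots,x_L)=e^{-1/2}\,\Phi(x_1/\sqrt L,\dots,x_L/\sqrt L).
  \end{equation*}
  By Lemma~\ref{L:product}, $|\Psi|\le1$ when all $|x_k|\le1$. Define
  trigonometric polynomials $f_\mu$ on $\bbT^d$, indexed by the
  strings $\mu$ of at most $r$ digits $0,\dots,L-1$, as follows. If
  $\mu$ has length $r$, let $f_\mu=z^{\alpha(\mu)}$. Otherwise let
  \begin{equation*}
    f_\mu=\Psi(f_{(\mu,0)},\dots,f_{(\mu,L-1)}).
  \end{equation*}
  Then $|f_\mu|\le1$ on $\bbT^d$ for every $\mu$.

  Each term in the full expansion of $f_\mu$ is a constant multiple of
  a product $\prod_{\nu\in V}z^{\pm\alpha(\nu)}$, where $V$ is a
  nonempty set of extensions of $\mu$. We claim that for each $j$,
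  the element of $V$ with the largest value of $h_j$ carries a plus
  sign. This is clear when $\mu$ has length $r$. In general, the
  values of $h_j$ on the extensions of $(\mu,0),\dots,(\mu,L-1)$ fill
  consecutive blocks, in either increasing or decreasing order. The
  largest value in a term therefore comes from the first or the last
  factor in \eqref{Phi}. Neither factor is conjugated, and the claim
  follows by downward induction on the length of $\mu$.

  Let $f=f_\mu$, where $\mu$ is the empty string. A power of $3$
  exceeds the sum of all smaller powers of $3$, so the claim shows
  that every exponent in $f$ is positive. Thus $f$ is a polynomial in
  the Schur class. An integer has only one representation as a sum of
  distinct powers of $3$ with signs. Hence $z^{\alpha(\nu)}$ arises
  only from $V=\{\nu\}$, that is, from the linear terms of $\Psi$ at
  each of the $r$ stages. Its coefficient is $(eL)^{-r/2}$.
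\end{proof}

\begin{corollary}\label{C:agler}
  Let $d\ge3$ and $\lambda>0$. There is a polynomial $f$ in the Schur
  class on $\bbD^d$ such that, for every $\varphi$ in the Schur-Agler
  class, $\|f-\lambda\varphi\|_2\ge\frac15$ and some Taylor
  coefficient of $f$ has greater modulus than the corresponding
  coefficient of $\lambda\varphi$.
\end{corollary}

\begin{proof}
  Take $\Lambda$ and $f$ from Theorem~\ref{T:agler} for three
  variables, and put $g=L^{-3/2}\sum_{\alpha\in\Lambda}z^\alpha$.
  Then $\|g\|_2=1$ and $\ip fg=e^{-3/2}>\frac15$. Since
  $\varphi(z_1,z_2,z_3,0,\dots,0)$ is in the Schur-Agler class on
  $\bbD^3$,
  \begin{equation*}
    |\ip{\lambda\varphi}{g}|
    \le\lambda L^{-3/2}\sum_{\alpha\in\Lambda}|c_\alpha|
    \le\frac{6\lambda}{\sqrt L}\,.
  \end{equation*}
  Both assertions hold once $6\lambda/\sqrt L<e^{-3/2}-\frac15$.
\end{proof}

Together with \cite{KX}, this shows that the truncation
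\eqref{truncation} can be carried out within a constant multiple of
the Schur-Agler class if and only if $d\le2$. Corollary~\ref{C:agler}
also implies that von Neumann's inequality for three commuting
contractions does not hold up to a constant. That consequence is the
theorem of Ray \cite{ray}, and it is not claimed here as new.

\section{Concluding remarks}\label{S:remarks}

\subsection*{Estimates at other points}
The Schur and Schur-Agler classes are invariant under M\"obius
transformations in the separate variables. For $w\in\bbD^d$, the
inequalities \eqref{main} and \eqref{agler} therefore hold for the
Taylor coefficients of
\begin{equation*}
  \varphi\Big(\frac{z_1+w_1}{1+\bar w_1z_1},\dots,
              \frac{z_d+w_d}{1+\bar w_dz_d}\Big),
\end{equation*}
with $1-|\varphi(w)|^2$ in place of $1-|\varphi(0)|^2$. In this form
they are Schwarz-Pick inequalities for the invariant derivatives of
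$\varphi$ at $w$.

\subsection*{Some open problems}
We mention three questions which our methods do not answer.

\noindent 1. Does $\bbD^3$ have the truncation property?
Lemma~\ref{L:lattice} needs a lower and an upper bound for each of two
exponents, and each of these four bounds comes from analyticity in a
different variable. By \cite{KX} and Theorem~\ref{T:truncation}, the
tridisk is the only case which remains.

\noindent 2. Kislyakov \cite{kislyakov1981} proved for $d\le2$ that
every square summable family indexed by $\bbN^d$ is dominated in
modulus by the Taylor coefficients of a bounded analytic function. By
Theorem~\ref{T:agler}, no such result holds with a uniform constant
for the Schur-Agler class when $d\ge3$. Does it hold for the Schur
class? The inequality \eqref{main} is no obstruction, because its
inner sums allow cancellation.

\noindent 3. For $d\ge4$, the interpolation spaces in \eqref{jones}
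are proper subspaces of $H^p$. Can they be described in
function-theoretic terms?

\end{document}
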